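\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Round}{Round}

\title{A Memory Threshold for the Sample Complexity of\\
Stochastic Nonconvex Optimization}
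\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Single-loop variance-reduced methods find an $\eps$-stationary point of a smooth
nonconvex expectation from $O(\eps^{-3})$ samples while storing only a few vectors.
The known matching lower bounds concern oracle algorithms in high dimension.
In low dimension no such bound can hold for all algorithms, because storing
$\Ot(\eps^{-2})$ samples is enough.
We prove that memory accounts for this gap.
For every $\delta>0$ we construct an explicit smooth and Lipschitz loss, with
dimension and data length polylogarithmic in $1/\eps$, on which every streaming
algorithm with at most $\eps^{-2}/\polylog(1/\eps)$ bits of memory needs
$\eps^{-3+\delta}$ samples.
The algorithm knows the loss, sees each data point in full, and has unlimited
computing power.
If only the expected loss is assumed smooth, the bound becomes $\eps^{-4+\delta}$.
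The sample complexity therefore has a threshold.
Its exponent stays at $3$ (respectively $4$) as the memory grows from
polylogarithmic to almost $\eps^{-2}$ bits, and then drops to $2$ within a
polylogarithmic window.
Below the threshold, hybrid variance reduction and SGD have the best exponents
among all streaming algorithms.
\end{abstract}

\section{Introduction}\label{sec:intro}
This paper concerns the stochastic and possibly nonconvex problem
\begin{equation}\label{eq:prob}
\min_{x\in\R^p}\Big\{ f(x):=\E_{z\sim P}\big[f_z(x)\big]\Big\},
\end{equation}
where the loss $f_z(x)$ is known and the distribution $P$ is accessible only
through independent samples. We seek a point with $\norm{\nabla f(x)}\le\eps$.
Problem \eqref{eq:prob} is the composite model of Tran-Dinh, Pham, Phan and
Nguyen \cite{TPPN} with zero regularizer, so our lower bounds apply to that model
as well.

The hybrid SARAH-SGD method of \cite{TPPN} has two attractions. It needs
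$O(\eps^{-3})$ samples, and it has essentially the memory footprint of SGD.
In low dimension, however, $\eps^{-3}$ is not the statistical limit. An algorithm
that stores its data and reuses it needs only $\Ot(p\eps^{-2})$ samples.

\subsection{Goals, approach, and contribution}
\noindent\textbf{\textit{Goals:}}
We ask whether a better estimator can close this gap with little memory. If it
cannot, we ask how much memory is needed before one can do better than
$\eps^{-3}$. We want an answer that covers all uses of the memory, such as
momentum vectors, curvature information, sketches and replay buffers.

\medskip\noindent\textbf{\textit{Approach:}}
We hide a chain of $N$ short addresses in $P$. Each sample is correlated, with a
small bias $\alpha$, with every link of the chain. An algorithm that knows one
address can compute the next from $\Ot(\alpha^{-2})$ samples. The same samples
serve for every link, so storing them reveals the whole chain. We show that with
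$\alpha^{-2}$ bits of memory each link must instead be paid for with fresh samples.
We then build a loss whose approximate stationary points all display the last
address.

\medskip\noindent\textbf{\textit{Contribution:}}
Let $\lambda\in[1,1/\eps]$ be the smoothness constant of the individual losses,
with all other problem constants equal to one.
\begin{itemize}
\item[(a)] Our main result is Theorem~\ref{th:main}. In polylogarithmic
dimension, every streaming algorithm with at most $\eps^{-2}/\polylog(1/\eps)$
bits needs $\lambda\eps^{-3+\delta}$ samples, for any fixed $\delta>0$. Standard
methods show that the exponent of the sample bound and the location of the
threshold are both optimal (Corollary~\ref{co:threshold}).
\item[(b)] We prove a memory--sample lower bound for following a noisy hidden
chain (Theorem~\ref{th:chain}). It adds up the costs of $N$ links while allowing
an amount of memory that does not shrink with $N$.
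\item[(c)] We construct a smooth landscape in polylogarithmic dimension that
depends linearly on the chain and encodes $N$ links with a total descent of
$N^{1+\delta}$, up to logarithms (Section~\ref{sec:loss}).
\end{itemize}

\subsection{Related work}
SGD needs $O(\eps^{-4})$ samples when $f$ is smooth \cite{GL}. Under average
smoothness the SARAH estimator \cite{SARAH} leads to $O(\eps^{-3})$, first with a
double loop \cite{SPIDER} and then with a single loop \cite{STORM,TPPN}.
Arjevani et al.\ \cite{ACDFSW}, building on \cite{CDHS}, proved both rates optimal
for stochastic first-order oracles. Peng, Tang and Jia \cite{PTJ} recently proved
the optimal finite-sum bound under individual smoothness, using weakly biased
signs. They list lower bounds in fixed dimension as an open direction. On the
statistical side, uniform convergence of gradients gives a sample size of order
$p\eps^{-2}$ up to logarithms \cite{MBM}. Table~\ref{tab} places our results among
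these.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|c|c|c|c}\toprule
\textbf{Result} & \textbf{Samples} & \textbf{Memory (bits)} & \textbf{Dimension}
& \textbf{Access}\\ \midrule
SGD \cite{GL} & $O(\eps^{-4})$ & $\Ot(p)$ & any & gradients\\
Hybrid, STORM \cite{TPPN,STORM} & $O(\lambda\eps^{-3})$ & $\Ot(p)$ & any & gradients\\
Stored data (cf.\ \cite{MBM}) & $\Ot(p\eps^{-2})$ & $\Ot(Bp\eps^{-2})$ & any
& data points\\ \midrule
Lower bounds \cite{ACDFSW} & $\Omega(\eps^{-3})$, $\Omega(\eps^{-4})$ & any
& $\mathrm{poly}(1/\eps)$ & gradients\\
\textbf{This paper} & $\ge\lambda\eps^{-3+\delta}$ & $\eps^{-2}/\polylog$
& $\polylog$ & data points\\ \bottomrule
\end{tabular}
\caption{Sample complexity of \eqref{eq:prob}. Here $B$ is the length of a data
point in bits, which is polylogarithmic in our lower bound. The two bounds of
\cite{ACDFSW} hold with and without average smoothness, respectively.}\label{tab}
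\end{table}

Memory--sample lower bounds go back to \cite{SVW} and to Raz's theorem on
learning parities \cite{Raz}. They are known for correlation detection \cite{DS},
for high-accuracy linear regression \cite{SSV}, and for several natural learning
models \cite{BBS}. For $k$-bit parities with bias $\alpha$, Garg, Kothari, Liu and
Raz \cite{GKLR} show that $\Omega(k^2/\alpha)$ bits or exponentially many samples
are needed. We need the dependence $\alpha^{-2}$, though for far fewer samples,
and we prove it by another method. Memory--query trade-offs in convex optimization
\cite{WS,MSSV} concern memory between $p$ and $p^2$ in an oracle model. We know of
no earlier memory--sample lower bound for finding stationary points.

Several of our tools are borrowed. Splitting a product at its $\ell$-th
nontrivial factor is the device of Forbes and Kelley \cite{FK}. The weights in
Lemma~\ref{le:extra} come from the dual polynomial for the OR function
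\cite{Spalek}. Pointer chasing is a classical source of sequential hardness
\cite{NW}, and hiding a path in a low-dimensional landscape goes back to
\cite{Vavasis}; see also \cite{BM,HY}.

\subsection{Comparison}
\paragraph{(a) Oracle access vs.\ full access.}
Oracle bounds rely on the algorithm seeing the loss only where it queries. Here
the loss is public. The algorithm may evaluate any derivative of $f_z$ at any
number of points, or work directly with the bits of $z$.

\paragraph{(b) Trade-off vs.\ threshold.}
One might expect additional memory to reduce the sample size gradually. In the
worst case it does not. A buffer of $\eps^{-1.99}$ data points gives no better
exponent than two vectors do, although it is superpolynomially larger than both
the dimension and a single data point.

\paragraph{(c) Convex vs.\ nonconvex.}
For convex $f$, a stochastic gradient method that stores logarithmically many
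vectors reaches $\Ot(\eps^{-2})$ samples \cite{FSSSSW}. The gap proved here is
therefore specific to nonconvex problems.

\subsection{Paper organization}
Section~\ref{sec:model} fixes the assumptions and the model.
Section~\ref{sec:chain} introduces hidden chains and proves the lower bound for
them. Section~\ref{sec:loss} builds the landscape. Section~\ref{sec:main} states
and proves the main results. The routine proofs are in the appendix.

\section{Notation, Assumptions, and the Streaming Model}\label{sec:model}
\subsection{Notation}
We write $\norm{\cdot}$ for the Euclidean norm, $\norm{\cdot}_1$ for the total
mass of a signed measure, and $[n]:=\{1,\dots,n\}$. The logarithm $\log$ is to
base $2$, and $\ln$ is the natural one. For $\theta\in\{\pm1\}^m$ and
$a\in\F_2^m$, let $\theta^a:=\prod_{i:\,a_i=1}\theta_i$. We put
$\clip(s):=\max\{-1,\min\{1,s\}\}$. A quantity is $\polylog$ if it is at most a
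fixed power of $\log(1/\eps)$, and $\Ot$ hides powers of $\log(p/\eps)$.

\subsection{Assumptions}
Throughout, $0<\eps\le1/2$ and $1\le\lambda\le1/\eps$, and a data point is a
string of $B$ bits.

\begin{assumption}[Individual losses]\label{as:1}
For all $z$ and $x$ we have $\norm{\nabla f_z(x)}\le1$, and $\nabla f_z$ is
$\lambda$-Lipschitz.
\end{assumption}

\begin{assumption}[Expected loss]\label{as:2}
$\nabla f$ is $1$-Lipschitz, and $f(0)-\inf f\le1$.
\end{assumption}

For $\lambda=1$ these imply the average smoothness and bounded variance
conditions of \cite{TPPN} with $L=\sigma=1$. For $\lambda=1/\eps$ variance
reduction has no advantage over SGD. A lower bound for that case holds in
particular when nothing is assumed about the smoothness of $f_z$.

\subsection{Streaming algorithms}
\begin{definition}\label{de:alg}
A \emph{streaming algorithm with $S$ bits and $n$ samples} has states
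$M_0,\dots,M_n$ in a set of at most $2^S$ elements. The state $M_0$ is fixed,
$M_i$ is an arbitrary function of $(i,M_{i-1},z_i)$, and the output is an
arbitrary function of $M_n$. Here $z_1,\dots,z_n$ are independent samples from
$P$. All these functions may depend on the loss and on a random string that is
not counted as memory. The algorithm \emph{finds an $\eps$-stationary point} if
its output $\hat x$ satisfies $\norm{\nabla f(\hat x)}\le\eps$ with probability at
least $2/3$.
\end{definition}

Only the information carried from one sample to the next is charged. The
criterion $\E\norm{\nabla f(\hat x)}^2\le\eps^2$ of \cite{TPPN} implies ours with
$2\eps$ in place of $\eps$. Our lower bounds are averages over a random $P$, so we
may fix the random string and treat the algorithm as deterministic.

\section{Hidden Chains: Definition and Fundamental Properties}\label{sec:chain}
\subsection{The construction}
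Fix a bias $\alpha\in(0,1/16]$, a length $N\ge1$, an even integer $\ell\ge2$ and an
integer $k\ge128$. Put
\[
w:=\lfloor 1/(16\alpha^2)\rfloor,\qquad n:=Nw,\qquad r:=4\ell^2,\qquad m:=rk,
\]
and assume that
\begin{equation}\label{eq:cond}
16\alpha^2\ell N\le1\qquad\text{and}\qquad 2^k\ge2n^{4\ell}.
\end{equation}
An \emph{address} is a vector in $\{\pm1\}^m$, divided into $r$ \emph{blocks} of
length $k$. A \emph{chain} is a sequence of addresses
$\Theta=(\theta_0,\dots,\theta_N)$ in which $\theta_0$ is the all-ones vector. In
a random chain, $\theta_1,\dots,\theta_N$ are independent and uniform. We write
$\theta_{t,j}$ for the $j$-th coordinate of $\theta_t$ and set $\theta_{t,0}:=1$.

\begin{definition}\label{de:chain}
A sample $z=(a,\xi,j,y)$ from $P_\Theta$ is drawn as follows. The mask
$a\in\F_2^m$ and the index $j\in\{0,\dots,m\}$ are uniform. The signs
$\xi=(\xi_0,\dots,\xi_{N-1})$ are uniform and $\ell$-wise independent. These three
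objects are independent, and the label $y\in\{\pm1\}$ has conditional mean
\begin{equation}\label{eq:mean}
\clip\Big(\alpha\sum_{t=0}^{N-1}\xi_t\,\theta_t^{\,a}\,\theta_{t+1,j}\Big).
\end{equation}
The $t$-th summand is \emph{link $t$}. Its \emph{key} is $\theta_t$ and its
\emph{payload} is $\theta_{t+1}$.
\end{definition}

The vector $\xi$ is specified by $O(\ell\log 2N)$ bits \cite{ABI}, so a sample has
$O(m+\ell\log 2N)$ bits. For fixed $e_t\in\{0,\pm1\}$, $\ell$-wise independence
gives $\E(\sum_te_t\xi_t)^\ell\le(\ell N)^{\ell/2}$. By \eqref{eq:cond} and
Markov's inequality,
\begin{equation}\label{eq:tail}
\Pb\Big(\Big|\alpha\sum_te_t\xi_t\Big|>\tfrac12\Big)
\le(4\alpha^2\ell N)^{\ell/2}\le2^{-\ell}.
\end{equation}

A \emph{table} is an array $\tau=(\tau_{t,\theta,i})$ indexed by $0\le t<N$,
addresses $\theta$, and $0\le i\le m$. The table of the chain and its estimator
are
\begin{equation}\label{eq:table}
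\tau^\star_{t,\theta,i}:=\one\{\theta=\theta_t\}\,\theta_{t+1,i},\qquad
\hat\tau_{t,\theta,i}(z):=\frac{m+1}{\alpha}\,\one\{j=i\}\,y\,\xi_t\,\theta^a .
\end{equation}

\begin{lemma}\label{le:decode}
For every chain, $\norm{\E\hat\tau(z)-\tau^\star}_\infty\le(m+1)N2^{-\ell}$.
\end{lemma}

\begin{proof}
We have $\E[\xi_s\xi_t]=\one\{s=t\}$ and
$\E[\theta^a\theta_t^a]=\one\{\theta=\theta_t\}$. So the estimator would be unbiased
without the clipping in \eqref{eq:mean}. By \eqref{eq:tail}, for fixed $a$ and $j$
the clipping acts with probability at most $2^{-\ell}$, and it changes the mean of
$y$ by at most $\alpha N$.
\end{proof}

\subsection{Two basic estimates}
The first estimate says that $S$ bits correlate with low-degree functions of a
hidden key about as well as $O(S/k)$ stored samples would. The bound does not grow
with the length of the stream.

\begin{lemma}\label{le:memory}
Let $z_1,\dots,z_n$ be independent, let $a_i=a_i(z_i)$ be uniform on $\F_2^k$, and
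let $|h_i(z_i)|\le\beta$. Let $M$ be any random variable with at most $2^S$ values.
For a family $\mathcal I$ of $\ell$-element subsets of $[n]$ and
$c\in\{\pm1\}^k$, put
\[
Z_c:=\sum_{I\in\mathcal I}\ \prod_{i\in I}h_i(z_i)\,c^{a_i}.
\]
If $2^k\ge2n^{4\ell}$ and $R:=\lceil4S/k\rceil+4$, then
\[
2^{-k}\sum_c\E\big[(\E[Z_c\mid M])^2\big]\le2(\beta^2R)^\ell .
\]
\end{lemma}

\begin{proof}
Given $M$, draw two independent copies $z,z'$ of the sequence from its conditional
law. Each copy has the original marginal law, and the left side equals
$2^{-k}\sum_c\E[Z_c(z)Z_c(z')]$. Write $a_I:=\sum_{i\in I}a_i$. Averaging over $c$
removes every pair $(I,I')$ with $a_I\ne a'_{I'}$. So the left side is at most
$\beta^{2\ell}\E X$, where $X\le n^{2\ell}$ counts the pairs of $\ell$-element sets
with $a_I=a'_{I'}$.

Call $I$ \emph{matched} if it is the first member of such a pair. Let $\rho$ be the
rank over $\F_2$ of the indicator vectors of the matched sets. A subspace of
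dimension $\rho$ projects injectively onto some $\rho$ coordinates. Hence it has at
most $(\rho+1)^\ell$ vectors of weight at most $\ell$, and this bounds the number
of matched sets.

If some $I$ has two partners, then a nonempty set of at most $2\ell$ of the $a'_i$
sums to zero. This has probability at most $n^{2\ell}2^{-k}$, because the $a'_i$
are independent and uniform.

It remains to bound $\Pb(\rho\ge R)$. Let $q$ be the probability of this event when
$a$ and $a'$ are independent. If $I_1,\dots,I_R$ have linearly independent
indicators, then $a_{I_1},\dots,a_{I_R}$ are independent and uniform. A union bound
gives $q\le(n^{2\ell}2^{-k})^R\le2^{-kR/2}$. Given a value of $M$ with probability
$\pi$, each copy has density at most $1/\pi$ with respect to its marginal law. That
value therefore contributes at most $\pi\min\{1,q/\pi^2\}\le\sqrt q$. Summing over
the values of $M$ gives $\Pb(\rho\ge R)\le2^{S-kR/4}\le2^{-k}$.

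Outside these two events $X\le R^\ell$. Thus
$\E X\le R^\ell+n^{2\ell}(n^{2\ell}+1)2^{-k}\le2R^\ell$.
\end{proof}

The second estimate recovers a low-degree polynomial at an address from its values
at addresses in which at least one block has been forgotten. For $U\subseteq[r]$,
let $\theta^{[U]}$ be obtained from $\theta$ by redrawing the blocks in $U$
uniformly at random.

\begin{lemma}\label{le:extra}
Let $U_i$ be a uniform subset of $[r]$ of size $i^2$, for $1\le i\le2\ell$. There
are numbers $c_1,\dots,c_{2\ell}$ with $1+\sum_i|c_i|\le\Gamma:=3\sqrt\ell$ such that
\[
g(\theta)=\sum_{i=1}^{2\ell}c_i\,\E\,g\big(\theta^{[U_i]}\big)
\]
for every address $\theta$ and every polynomial $g$ of degree less than $2\ell$.
\end{lemma}

The proof is in Appendix~\ref{app:extra}.

\subsection{One-link analysis}
Fix a streaming algorithm with $S\le\alpha^{-2}$ bits and $n$ samples. To \emph{cut
link $t$ at} a nonempty set $U\subseteq[r]$ is to draw $\theta_{t+1}^{[U]}$ once
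and use it as the payload of link $t$ in the first $(t+1)w$ samples. Later samples
use the true payload. Keys are never changed.

A \emph{pattern} $\Cc$ is a set of cuts on distinct links. Let $\nu_\Cc(\Theta)$ be
the law of $M_n$ under these cuts, averaged over the redrawn blocks. For a linear
combination $\nu$ of such laws, let $\norm{\nu}:=\E_\Theta\norm{\nu(\Theta)}_1$,
where $\Theta$ is a random chain. If $\Cc$ does not cut link $t$, define
\[
\Kc_t\nu_\Cc:=\sum_{i=1}^{2\ell}c_i\,\E_{U_i}\,\nu_{\Cc\cup\{(t,U_i)\}},
\]
and extend this linearly to formal combinations of patterns. Operators on
different links commute.

\begin{lemma}\label{le:link}
Suppose that $\Cc$ does not cut link $t$, and that it cuts link $t-1$ if $t\ge1$.
Then $\norm{(\mathrm{Id}-\Kc_t)\nu_\Cc}\le8\Gamma n2^{-\ell}$.
\end{lemma}

\begin{proof}
Call the first $tw$ samples \emph{early} and the next $w$ samples \emph{current}.
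If $t\ge1$, let $c\in\{\pm1\}^k$ be a block of $\theta_t$ that is redrawn in the
cut of link $t-1$. If $t=0$, there are no early samples and $c$ plays no role.
Condition on the rest of $\Theta$ and on all the redrawn blocks of $\Cc$. The block
$c$ is still uniform. In the early samples it occurs only in the key of link $t$.

Let a free variable $\pi\in\{\pm1\}^m$, with $\pi_0:=1$, stand for the payload of
link $t$ in the early and current samples. Let $\nu(c,\pi)$ be the resulting law of
$M_n$. We show that
\begin{equation}\label{eq:lowdeg}
\nu(c,\pi)=g(c,\pi)+e(c,\pi),\qquad
\max_\pi\ \E_c\norm{e(c,\pi)}_1\le8n2^{-\ell},
\end{equation}
where $g(c,\cdot)$ is a measure-valued polynomial of degree less than $2\ell$. This
proves the lemma: $\mathrm{Id}-\Kc_t$ annihilates $g$ by Lemma~\ref{le:extra}, and
it evaluates $e$ at payloads independent of $c$, with total weight at most $\Gamma$.

\emph{Step 1: Likelihood ratios.}
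In an early or current sample, write the argument of \eqref{eq:mean} as
$Y+\alpha\xi_t\theta_t^a\pi_j$, where $Y$ comes from the other links. Change the
mean of $y$ to zero whenever $|Y|>1/2$. By \eqref{eq:tail}, this changes $\nu$ by
at most $2n2^{-\ell}$, and no clipping remains.

Let $P^0$ be the law under which $y$ has mean $Y\one\{|Y|\le1/2\}$. The samples are
independent under $P^0$, and the modified $i$-th sample has density $1+q_i$ with
respect to it, where
\[
q_i=\one\{|Y|\le\tfrac12\}\,\frac{\alpha\,y\,\xi_t\,\theta_t^a\,\pi_j}{1+yY}.
\]
We have $|q_i|\le2\alpha$ and $\E^0q_i=0$, and $q_i$ has degree at most one in
$\pi$. For an early sample, $P^0$ does not depend on $c$. Moreover
$q_i=h_i\,c^{a_i}$, where $a_i$ is the corresponding block of the mask and $h_i$
does not depend on $c$.

\emph{Step 2: Early samples.}
Expand the product of the densities, and group the terms of degree at least $\ell$
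by the position $s$ of their $\ell$-th factor:
\begin{equation}\label{eq:split}
\prod_{i\le tw}(1+q_i)=\sum_{|I|<\ell}\prod_{i\in I}q_i
+\sum_{s\le tw}Z^s\prod_{s<i\le tw}(1+q_i),\qquad
Z^s:=\sum_{|I|=\ell,\ \max I=s}\ \prod_{i\in I}q_i .
\end{equation}
The $s$-th term of the last sum defines a signed measure on the states at time $s$,
of mass $\E^0|\E^0[Z^s\mid M_s]|$. The factors $1+q_i$ with $i>s$ then apply a
Markov kernel, which cannot increase the mass.

Since $S\le\alpha^{-2}$, $k\ge128$ and $\alpha\le1/16$, we have
$R\le1/(16\alpha^2)$. Lemma~\ref{le:memory} with $\beta=2\alpha$ and the
Cauchy--Schwarz inequality bound the average of this mass over $c$ by
$\sqrt2\,2^{-\ell}$. The whole last sum in \eqref{eq:split} thus has average mass
at most $\sqrt2\,n2^{-\ell}$.

\emph{Step 3: Current samples.}
Here $c$ is treated as known. Write the product of the $w$ densities as $V+V'$,
where $V$ collects the terms with fewer than $\ell$ factors $q_i$. Distinct
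products of the $q_i$ are orthogonal under $P^0$, so
\[
\E^0(V')^2\le\sum_{d\ge\ell}(4\alpha^2w)^d\le\tfrac43\,4^{-\ell}.
\]
Hence $\E^0|V'|\le2\cdot2^{-\ell}$ and $\E^0|V|\le2$.

\emph{Step 4: Conclusion.}
Let $g$ be the measure obtained by using the first sum in \eqref{eq:split} for the
early samples and $V$ for the current ones. The later samples apply a Markov kernel
that does not depend on $\pi$. So $g$ has degree at most $2\ell-2$ in $\pi$.
Dropping $V'$ costs at most $2\cdot2^{-\ell}$. Dropping the last sum in
\eqref{eq:split} afterwards costs at most $2\sqrt2\,n2^{-\ell}$ on average. With
Step 1 this gives \eqref{eq:lowdeg}.
\end{proof}

\subsection{The lower bound for the whole chain}
\begin{theorem}\label{th:chain}
Assume \eqref{eq:cond}, and let $\Theta$ be a random chain. A streaming algorithm
with $S\le\alpha^{-2}$ bits and $n=N\lfloor1/(16\alpha^2)\rfloor$ samples from
$P_\Theta$ outputs $\theta_N$ with probability at most
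\[
5n\,2^{-\ell}\,(6\sqrt\ell)^{\lceil\log N\rceil+1}.
\]
\end{theorem}

The operators $\Kc_t$ have signed coefficients. An induction from one link to the
next would multiply the error by about $\Gamma$ at every link. We halve the chain
instead, so that this factor is paid only $\lceil\log N\rceil$ times.

\begin{proof}
For $-1\le s<t<N$, let $\eta(s,t)$ be the largest value of
$\norm{(\mathrm{Id}-\Kc_t)\nu_\Cc}$ over all patterns $\Cc$ that cut link $s$ and
cut none of the links $s+1,\dots,t$. Link $-1$ counts as always cut.
Lemma~\ref{le:link} says that $\eta(t-1,t)\le8\Gamma n2^{-\ell}$.

Let $s<q<t$ and let $\Cc$ be such a pattern. Then
\[
(\mathrm{Id}-\Kc_t)\nu_\Cc
=(\mathrm{Id}-\Kc_q)(\mathrm{Id}-\Kc_t)\nu_\Cc+(\mathrm{Id}-\Kc_t)\Kc_q\nu_\Cc .
\]
The combination $(\mathrm{Id}-\Kc_t)\nu_\Cc$ has total weight at most $\Gamma$, and
its patterns are admissible for $\eta(s,q)$. The combination $\Kc_q\nu_\Cc$ has
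total weight at most $\Gamma$, and its patterns are admissible for $\eta(q,t)$.
Therefore
\[
\eta(s,t)\le\Gamma\,\eta(s,q)+\Gamma\,\eta(q,t).
\]
Choosing $q$ in the middle at each step gives
$\eta(-1,N-1)\le(2\Gamma)^{\lceil\log N\rceil}\,8\Gamma n2^{-\ell}$.

The actual law of $M_n$ is $\nu_\emptyset$, and it is within $\eta(-1,N-1)$ of
$\Kc_{N-1}\nu_\emptyset$. A cut of link $N-1$ lasts for all $n$ samples, and
$\theta_N$ is not the key of any link. Under such a cut, at least one block of
$\theta_N$ is independent of $M_n$, so the output equals $\theta_N$ with
probability at most $2^{-k}$. The actual success probability is therefore at most
$\Gamma2^{-k}+\eta(-1,N-1)$. Since $k\ge\ell$, the stated bound follows.
\end{proof}

\begin{remark}[Parities with noise]\label{re:lpn}
The same argument applies to a single noisy parity, where $y$ has mean
$\alpha c^a$ for a uniform $c\in\{\pm1\}^k$. Let $\alpha\le1/8$, $k\ge16$,
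$2\le n\le2^{\sqrt k/4}$ and $S\le k/(32\alpha^2)$. Use \eqref{eq:split} with
$\ell=\lfloor(k-1)/(4\log n)\rfloor\ge2\log n$. After averaging over $c$, the terms
of degree $1,\dots,\ell-1$ have mass at most $n^\ell2^{-k}$. By
Lemma~\ref{le:memory}, the terms of higher degree have mass at most
$\sqrt2\,n2^{-\ell}$. So the stream cannot be told from a uniform one with
advantage better than $O(1/n)$. This gives the dependence $\alpha^{-2}$ on the
noise in this range of $n$. It says nothing about the exponentially long streams
treated in \cite{GKLR}.
\end{remark}

\section{A Hard Landscape in Low Dimension}\label{sec:loss}
The constructions of \cite{ACDFSW,CDHS} use a new coordinate for each link. We must
reuse coordinates, so we store addresses in the digits of a counter. A register for
a high digit has a deep well. Its depth pays for erasing all the registers of the
lower digits.

\subsection{The construction}
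Let $N=b^H$ with integers $b\ge2$ and $H\ge1$. The variable $x$ consists of
\emph{registers} in $\R^m$. There is one register $u_{h,d}$ for each \emph{level}
$0\le h<H$ and \emph{digit} $1\le d<b$, and one \emph{output register}. Thus
$p=(H(b-1)+1)m$.

Write $t=\sum_ht_hb^h$ in base $b$. For $1\le t<N$, let $h(t)$ be the position of
the lowest nonzero digit, and let $u^t$ denote the register $u_{h(t),\,t_{h(t)}}$.
Let $u^N$ denote the output register. Set
\[
\kappa:=\frac1{16\sqrt m},\qquad R_0:=64m,\qquad A_h:=(2^{10}m)^{h+2}\,b^h .
\]
Fix a nondecreasing $C^2$ function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$
on $[1,\infty)$ and $\chi'\le2$. We use four building blocks.

\begin{itemize}
\item \textbf{Alignment.} Let $\mu_\theta(u):=-\ln\sum_je^{-\theta_ju_j}$, where
$\theta_j$ is here the $j$-th coordinate of the address $\theta$. Then
$\nabla\mu_\theta=(\theta_j\pi_j)_j$ for the probability vector
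$\pi_j=e^{\mu_\theta-\theta_ju_j}$. Hence $\norm{\nabla\mu_\theta}\le1$,
$\norm{\nabla^2\mu_\theta}\le1$, and
\begin{equation}\label{eq:mu}
\mu_\theta\le\min_j\theta_ju_j\le\mu_\theta+\ln m,\qquad
\ip{\nabla\mu_\theta,\theta}=1,\qquad
\ip{\nabla\mu_\theta,u}\le\mu_\theta+\ln m .
\end{equation}
The last inequality holds because the difference
$\ip{\nabla\mu_\theta,u}-\mu_\theta$ is the entropy of $\pi$. For each $u$, at most
one address has $\mu_\theta(u)>0$.

\item \textbf{Wells.} Let $W_h(s):=2\sqrt m\int_0^s\chi(q)\chi(A_h+1-q)\,dq$. Then
$W_h=0$ on $(-\infty,0]$ and $0\le W_h\le4\sqrt mA_h$. Also
$0\le W_h'\le2\sqrt m$, with $W_h'=2\sqrt m$ on $[1,A_h]$.

\item \textbf{Radial maps.} Let $\varphi$ be the Huber function, defined by
$\varphi(0)=0$ and $\nabla\varphi(u)=u/\max\{R_0,\norm u\}$. Let
$\varsigma(u):=\frac u{\norm u}\int_0^{\norm u}(1-\chi(q/R_0-1))\,dq$. Then
$\varsigma(u)=u$ for $\norm u\le R_0$, $\norm\varsigma\le2R_0$, and
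$\norm{D\varsigma}\le1$.

\item \textbf{Switches.} Let
$s_{h,d}:=\chi\big((\norm{u_{h,d}}-R_0)/(A_h-R_0)\big)$ and $s_{h,0}:=1$. Then
$\norm{\nabla s_{h,d}}\le4/A_h$. Define
\[
\omega_{h,d}:=s_{h,d}\prod_{d'>d}(1-s_{h,d'}),\qquad
\Omega_t:=\prod_h\omega_{h,t_h},\qquad
\Omega_t^+:=\prod_{h>h(t)}\omega_{h,t_h}.
\]
For each $h$, the weights $\omega_{h,0},\dots,\omega_{h,b-1}$ form a probability
vector. If the switches of level $h$ are all $0$ or $1$, these weights select the
largest digit whose switch is on.
\end{itemize}

Let $g_{t,\theta}:=\chi(\mu_\theta(u^t)/A_0)$ for $t\ge1$, and
$g_{0,\theta}:=\one\{\theta=\theta_0\}$. For a table $\tau$, define
\begin{equation}\label{eq:G}
\begin{aligned}
G(x;\tau):={}&\sum_{t=1}^{N-1}\Omega_t^+\sum_\theta\tau_{t,\theta,0}\,
W_{h(t)}\big(\mu_\theta(u^t)\big)
+\kappa\sum_{t=0}^{N-1}\Omega_t\sum_\theta g_{t,\theta}
\sum_{j=1}^m\tau_{t,\theta,j}\,\varsigma_j(u^{t+1}),\\
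\Phi(x;\tau):={}&\sum_{\text{registers }u}\varphi(u)-G(x;\tau).
\end{aligned}
\end{equation}
We call the terms of the first sum \emph{wells} and those of the second
\emph{seeds}. The function $G$ is linear in $\tau$ and affine in each switch.

Suppose that $\norm\tau_\infty\le1$. The weights $\Omega_t$ sum to one, and so do
the weights $\Omega^+_t$ of the wells of any one register. The seeds therefore
total at most $2\kappa\sqrt mR_0=8m$ in absolute value. A switch of level $h$ occurs
only in the seeds and in the wells of lower levels. For all values of the switches
in $[0,1]$, these terms total at most
\begin{equation}\label{eq:depth}
8m+\sum_{h'<h}4\sqrt m\,bA_{h'}\le A_h/64
\end{equation}
in absolute value. With $h=H$, the same estimate gives $|G|\le A_H/64$.

\subsection{Properties of the landscape}
\begin{lemma}\label{le:smooth}
There is an absolute constant $c_0\ge1$ such that the following holds with
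$\Lambda:=c_0p$. If $\norm\tau_\infty\le1$, then the gradients of $G(\cdot\,;\tau)$
and of $\sum_u\varphi(u)$ are bounded by $\Lambda$ and are $\Lambda$-Lipschitz.
\end{lemma}

The proof is in Appendix~\ref{app:smooth}. The next lemma shows that the landscape
has no approximate stationary point before the end of the chain.

\begin{lemma}\label{le:stat}
Let $\tau^\star$ be the table of any chain. If
$\norm{\nabla\Phi(x;\tau^\star)}\le\kappa/2$, then $\sign(u^N)=\theta_N$.
\end{lemma}

\begin{proof}
We call the gradient of $-\Phi$ with respect to a register $u$ the \emph{force} on
$u$. Apart from $-\nabla\varphi(u)$ and the wells of $u$, it has three sources.
\begin{itemize}
\item The switch of $u$ contributes at most $2(A_h/64)(4/A_h)=1/8$, by
\eqref{eq:depth}.
\item The factors $\varsigma(u)$ in the seeds contribute at most
$\kappa\sqrt m=1/16$.
\item The gates $g_{t,\theta}$ that read $u$ contribute at most
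$(2/A_0)\,8m\le1/16$.
\end{itemize}
Together these have norm at most $1/4$. By hypothesis, every total force has norm
at most $\kappa/2\le1/32$.

\emph{Step 1: Every register is full or empty.}
We go down the levels. Suppose that all switches above level $h$ are $0$ or $1$.
Then a register $u$ of level $h$ has exactly one well with nonzero weight, and that
weight is one. It belongs to the time $t$ whose higher digits are the selected ones
and for which $u^t=u$. Write $\mu:=\mu_{\theta_t}(u)$.

If $1\le\mu\le A_h$, then by \eqref{eq:mu} the force along the unit vector
$\theta_t/\sqrt m$ is at least $2-1-1/4$. This is impossible.

If $\mu<1$ and $\norm u>R_0$, then the force along $u/\norm u$ is at most
\[
\frac{2\sqrt m\,(1+\ln m)}{R_0}-1+\frac14\le\frac1{16}-\frac34,
\]
where we used $1+\ln m\le2\sqrt m$. This is also impossible.

Two cases remain. Either $u$ is \emph{full}, meaning $\mu>A_h$, and then its switch
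is $1$. Or $u$ is \emph{empty}, meaning $\mu<1$ and $\norm u\le R_0$, and then its
switch is $0$ and has zero gradient. This continues the induction. The output
register has no well, so the radial test gives $\norm{u^N}\le R_0$.

\emph{Step 2: The counter is at its last value.}
All switches are now $0$ or $1$. Hence $\Omega_t=1$ for exactly one $t$, and all
other $\Omega_{t'}$ vanish. If $t\ge1$, the switch of $u^t$ is on, so $u^t$ is full
for the address $\theta_t$ and $g_{t,\theta_t}=1$. If $t=0$, then
$g_{0,\theta_0}=1$ by definition.

Let $u:=u^{t+1}$. If $t+1<N$, then at level $h(t+1)$ the digit of $t+1$ is one more
than that of $t$, and their higher digits agree. So the switch of $u$ is off, $u$
is empty, and its well is the one for $\theta_{t+1}$. In all cases
$\norm u\le R_0$, and the only active gate does not read $u$. The $j$-th coordinate
of the force on $u$, multiplied by $\theta_{t+1,j}$, is therefore at least
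\[
\kappa-\theta_{t+1,j}\,u_j/R_0 ,
\]
because the well, if there is one, contributes a nonnegative amount. It follows
that $\theta_{t+1,j}u_j\ge\kappa R_0/2=2\sqrt m$ for every $j$.

By \eqref{eq:mu}, $\mu_{\theta_{t+1}}(u)\ge2\sqrt m-\ln m\ge1$, so $u$ cannot be an
empty register. Hence $t+1=N$, and $\sign(u^N)=\theta_N$.
\end{proof}

\section{The Memory Threshold}\label{sec:main}
\subsection{The lower bound}
\begin{theorem}\label{th:main}
For every $\delta\in(0,1)$ there are $C,\eps_0>0$ with the following property. For
all $\eps\le\eps_0$ and $\lambda\in[1,1/\eps]$, there are an explicit loss $f_z(x)$
and a finite family of distributions such that:
\begin{itemize}
\item[\rm(a)] The dimension $p$ and the data length $B$ are at most
$\log^C(1/\eps)$.
\item[\rm(b)] Assumptions~\ref{as:1} and~\ref{as:2} hold for every distribution in
the family.
\item[\rm(c)] Consider any streaming algorithm with
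\[
S\le\frac{\eps^{-2}}{\log^C(1/\eps)}\ \text{ bits}\qquad\text{and at most}\qquad
\lambda\,\eps^{-3+\delta}\ \text{ samples}.
\]
For some distribution in the family, its output satisfies
$\norm{\nabla f(\hat x)}\le\eps$ with probability at most $\eps$.
\end{itemize}
\end{theorem}

\paragraph{Sample complexity comparison.}
We note three consequences before giving the proof.
\begin{itemize}
\item For $\lambda=1$, no streaming algorithm below the memory threshold improves
the exponent $3$ of \cite{SPIDER,STORM,TPPN}.
\item For $\lambda=1/\eps$, none improves the exponent $4$ of SGD. Storing the data
then reduces the sample size to roughly its square root.
\item The same bounds hold for oracle methods within the memory limit, whatever
the order of the derivatives and the number of queries per sample.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Parameters.} Let $J:=\lceil\log(1/\eps)\rceil$ and set
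\[
\ell:=2J^2,\qquad k:=20\ell J,\qquad m:=4\ell^2k,\qquad
b:=\big\lceil(2^{10}m)^{8/\delta}\big\rceil,\qquad
H:=\big\lfloor(1-\tfrac\delta4)\log_b(\lambda/\eps)\big\rfloor .
\]
Let $N:=b^H$, and take $p$, $\kappa$ and $\Lambda$ from Section~\ref{sec:loss}. The
quantities $m,b,H,p,\Lambda$ are all $\polylog$, with exponents that depend only on
$\delta$. Put
\[
\gamma:=\frac{4\eps}\kappa,\qquad \alpha:=2\gamma\Lambda(m+1),\qquad
\varrho:=\frac{3\gamma\Lambda}{\eps\lambda}.
\]
Then $\eps\le\alpha\le\eps\cdot\polylog$ and
$\varrho\ge\max\{1/\lambda,\,3\gamma\Lambda\}$.

From now on $\eps$ is small enough in terms of $\delta$. Since
$N\le\eps^{-2+\delta/2}$, we have $\alpha\le1/16$ and $16\alpha^2\ell N\le1$. Since
$n=Nw\le\eps^{-4}\le2^{4J}$, we have $2^k\ge2n^{4\ell}$. So \eqref{eq:cond} holds.
The family consists of the distributions $P_\Theta$, and the loss is
\[
f_z(x):=\gamma\varrho\,\Phi\big(x/\varrho\,;\hat\tau(z)\big).
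\]
It does not depend on $\Theta$, and (a) holds for $C$ large enough.

\emph{Proof of \textup{(b)}.}
We have $\norm{\hat\tau(z)}_\infty\le(m+1)/\alpha$. By Lemma~\ref{le:smooth} and
linearity in the table,
\[
\norm{\nabla f_z}\le2\gamma\Lambda(m+1)/\alpha=1,
\]
and $\nabla f_z$ is Lipschitz with constant $1/\varrho\le\lambda$.

The expected loss is $f(x)=\gamma\varrho\,\Phi(x/\varrho;\bar\tau)$ with
$\bar\tau:=\E\hat\tau(z)$. By Lemma~\ref{le:decode} and the choice of $\ell$,
\begin{equation}\label{eq:close}
\norm{\bar\tau-\tau^\star}_\infty\le(m+1)N2^{-\ell}\le\kappa/(4\Lambda).
\end{equation}
In particular $\norm{\bar\tau}_\infty\le2$, so $\nabla f$ is Lipschitz with constant
$3\gamma\Lambda/\varrho\le1$.

Next, $f(0)=0$, and $f\ge-\gamma\varrho A_H$ by \eqref{eq:depth}. The choice of $b$
gives $(2^{10}m)^H\le N^{\delta/8}$. Hence
\[
A_H\le\polylog\cdot N^{1+\delta/8}\le\polylog\cdot(\lambda/\eps)^{1-\delta/8}.
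\]
As $\gamma\varrho\le\polylog\cdot\eps/\lambda$, we get
$f(0)-\inf f\le\polylog\cdot\eps^{\delta/8}\le1$.

\emph{Proof of \textup{(c)}.}
If $\norm{\nabla f(\hat x)}\le\eps$, then
$\norm{\nabla\Phi(\hat x/\varrho;\bar\tau)}\le\kappa/4$. By \eqref{eq:close} and
Lemma~\ref{le:smooth}, $\norm{\nabla\Phi(\hat x/\varrho;\tau^\star)}\le\kappa/2$.
By Lemma~\ref{le:stat}, the signs of the output register of $\hat x$ equal
$\theta_N$.

For $C$ large enough, the memory bound in (c) implies $S\le\alpha^{-2}$. Moreover
\[
n=Nw\ge\frac{(\lambda/\eps)^{1-\delta/4}}{32\,b\,\alpha^2}
\ge\frac{\lambda\,\eps^{-3+\delta/2}}{\polylog}\ge\lambda\,\eps^{-3+\delta}.
\]
We may therefore pad the stream to $n$ samples and apply Theorem~\ref{th:chain}.
Averaged over the chain, the success probability is at most
$5\cdot2^{4J-2J^2}(9J)^{2J+1}\le\eps$. Some chain does no better than this average.
\end{proof}

\subsection{Matching upper bounds}
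Both upper bounds use standard arguments. We include them because memory is counted
here in bits. Algorithm~\ref{alg} uses the hybrid estimator of \cite{TPPN} with its
two samples taken equal, as in \cite{STORM}, and with normalized steps, as in
\cite{CM}. The map $\Round_\rho$ rounds to the grid $(\rho/\sqrt p)\mathbb Z^p$,
with error at most $\rho$.

\begin{algorithm}[ht]
\caption{(Normalized hybrid method with rounding)}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Initialization:} Set $x_0:=0$, $v_0:=0$, $\beta:=1-10^{-4}\eps^2$,
$\eta:=(1-\beta)/\lambda$, $\rho:=10^{-2}\eta\eps$.
\State Set $n:=\lceil10^6\lambda\eps^{-3}\rceil$ and draw $t_*$ uniformly from
$\{0,\dots,n-1\}$.
\For{$t:=1,\dots,t_*$}
\State $x_t:=\Round_\rho\big(x_{t-1}-\eta\,v_{t-1}/\norm{v_{t-1}}\big)$, where
$0/0:=0$.
\State $v_t:=\Round_\rho\big(\nabla f_{z_t}(x_t)
+\beta[v_{t-1}-\nabla f_{z_t}(x_{t-1})]\big)$.
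\EndFor
\State Output $x_{t_*}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:upper}
Suppose that Assumptions~\ref{as:1} and~\ref{as:2} hold.
\begin{itemize}
\item[\rm(a)] Algorithm~\ref{alg} finds an $\eps$-stationary point with
$O(\lambda\eps^{-3})$ samples and $O(p\log(p/\eps))$ bits.
\item[\rm(b)] An $\eps$-stationary point can be found by storing
$n=O(p\,\eps^{-2}\log(p/\eps))$ samples, which takes $nB$ bits. This does not use
the Lipschitz continuity of $\nabla f_z$.
\end{itemize}
\end{theorem}

The proof is in Appendix~\ref{app:upper}. Together with Theorem~\ref{th:main} it
locates the threshold.

\begin{corollary}\label{co:threshold}
Fix $\delta\in(0,1)$, let $C$ be as in Theorem~\ref{th:main}, and let $\eps$ be
small enough. Let $n^\star(S)$ be the least number of samples with which $S$ bits
suffice to find an $\eps$-stationary point for every loss with
$p,B\le\log^C(1/\eps)$ and every distribution, subject to Assumptions~\ref{as:1}
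and~\ref{as:2}. Then
\[
\begin{array}{ll}
\lambda\eps^{-3+\delta}\le n^\star(S)\le O(\lambda\eps^{-3})
&\text{if }\ \log^{C+2}(1/\eps)\le S\le\eps^{-2}\log^{-C}(1/\eps),\\[1ex]
\Omega(\eps^{-2})\le n^\star(S)\le\eps^{-2}\log^{C+2}(1/\eps)
&\text{if }\ S\ge\eps^{-2}\log^{2C+2}(1/\eps).
\end{array}
\]
\end{corollary}

\begin{proof}
Only the bound $\Omega(\eps^{-2})$ remains. In dimension one take
$f_z(x)=(\varphi_1(x)-zx)/2$, where $\varphi_1'=\clip$ and $z\in\{\pm1\}$ has mean
$3\eps$ or $-3\eps$. The two problems have disjoint sets of $\eps$-stationary
points, and telling the two coins apart takes $\Omega(\eps^{-2})$ samples.
\end{proof}

\begin{remark}[Scope]
The memory threshold is determined up to logarithms. The sample bound loses a
factor $\eps^\delta$, which comes from the overhead of each level of the counter,
and we have not optimized $C$. The results are for a single pass over independent
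samples. They do not cover algorithms that can reread a data set held in external
storage without being charged for it.
\end{remark}

\appendix
\section{Appendix: Properties of the Hard Instance}
\subsection{The proof of Lemma~\ref{le:extra}: Extrapolation}\label{app:extra}
Let $D:=2\ell$, so that $r=D^2$. By linearity we may take $g$ to be a multilinear
monomial. Suppose that it involves $s<D$ blocks. Its mean vanishes if one of these
blocks is redrawn, and it is unchanged otherwise. For a uniform set $U$ of size
$u$, we therefore have $\E\,g(\theta^{[U]})=Q(u)\,g(\theta)$ with
\[
Q(u)=\prod_{i=0}^{s-1}\frac{r-u-i}{r-i}.
\]
This is a polynomial of degree $s$ with $Q(0)=1$. The polynomial $i\mapsto Q(i^2)$
has degree less than $2D$, so its difference of order $2D$ vanishes:
\[
\sum_{i=-D}^D(-1)^i\binom{2D}{D+i}Q(i^2)=0 .
\]
Thus $\sum_{i=1}^Dc_iQ(i^2)=1$ for
$c_i:=2(-1)^{i+1}\binom{2D}{D+i}/\binom{2D}D$. Finally,
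\[
1+\sum_i|c_i|=4^D\Big/\binom{2D}D\le2\sqrt D\le3\sqrt\ell. \tag*{$\square$}
\]

\subsection{The proof of Lemma~\ref{le:smooth}: Regularity}\label{app:smooth}
For each register, $\nabla\varphi$ is bounded by one and is $1$-Lipschitz. This
gives the claim for $\sum_u\varphi(u)$.

Write $G(x;\tau)=\widehat G(s(x),x)$, where $\widehat G$ treats the switches as
independent variables in $[0,1]$. In each sum over $\theta$ in \eqref{eq:G}, at
most one address contributes to the value or to the first two derivatives at a
given point. Each function $W_h\circ\mu_\theta$ has first and second derivatives of
norm $O(\sqrt m)$. Each function
$\kappa\,g_{t,\theta}\sum_j\tau_{t,\theta,j}\varsigma_j$ has first and second
derivatives of norm $O(1)$, because $\norm\varsigma\le2R_0\le A_0$ and
$\norm{D^2\varsigma}=O(1/R_0)$.

The seeds, and the wells of each register, enter with weights that sum to one.
Hence, for fixed switches, the first and second derivatives of $\widehat G$ with
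respect to any one or two registers have norm $O(\sqrt m)$. Since $\widehat G$ is
affine in each switch, the same bound holds for its mixed derivatives with respect
to one switch and one register.

Now let $s$ be a switch of level $h$. By \eqref{eq:depth},
$|\partial_s\widehat G|\le A_h/32$ and
$|\partial_s\partial_{s'}\widehat G|\le A_h/16$ for every switch $s'$. Also
$\norm{\nabla s}\le4/A_h$ and $\norm{\nabla^2s}=O(1/A_h)$. By the chain rule, each
register block of $\nabla G$ and each $m\times m$ block of $\nabla^2G$ has norm
$O(\sqrt m)$. There are $p/m$ registers, so both $\nabla G$ and $\nabla^2G$ have
norm $O(p)$. \hfill$\square$

\section{The Proof of Theorem~\ref{th:upper}: Upper Bounds}\label{app:upper}
(a) Let $a:=1-\beta$ and $e_t:=v_t-\nabla f(x_t)$, and imagine that the loop runs
to $t=n$. We have $\norm{x_t-x_{t-1}}\le2\eta$ and
\[
e_t=\beta e_{t-1}+\zeta_t+r_t,\qquad\norm{r_t}\le\rho .
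\]
Here $\zeta_t$ is the conditionally centered version of
$\beta[\nabla f_{z_t}(x_t)-\nabla f_{z_t}(x_{t-1})]+a\nabla f_{z_t}(x_t)$. That
vector has norm at most $2\lambda\eta+a=3a$. The $\zeta_t$ are martingale
differences and $\norm{e_0}\le1$, so
\[
\E\norm{e_t}\le\beta^t+3\sqrt a+\rho/a\le\beta^t+0.04\,\eps .
\]
Smoothness of $f$ and the bound $\norm{\nabla f}\le1$ give
\[
f(x_{t+1})\le f(x_t)-\eta\norm{\nabla f(x_t)}+2\eta\norm{e_t}+\rho+2\eta^2 .
\]
Summing over $t$, we obtain
\[
\E\norm{\nabla f(x_{t_*})}
\le\frac1{\eta n}+\frac2{an}+0.08\,\eps+\frac\rho\eta+2\eta\le\frac\eps3 .
\]
Markov's inequality gives success probability at least $2/3$. The state
$(x_t,v_t)$ lies on the grid and has norm $O(n)$, so it takes $O(p\log(p/\eps))$
bits.

\medskip\noindent
(b) Let $\rho:=\eps^2/100$, and let $\mathcal G$ be the set of points of
$(\rho/\sqrt p)\mathbb Z^p$ with norm at most $5/\eps$. Then
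$\log|\mathcal G|=O(p\log(p/\eps))$. Let $\hat g$ be the average of the gradients
of the $n$ stored samples. Independent centered vectors of norm at most $2$ have an
average of norm greater than $s$ with probability at most $2e^{-ns^2/8}$
\cite{Pinelis}. For the stated $n$, a union bound shows that with probability at
least $2/3$ we have $\norm{\hat g-\nabla f}\le\eps/4$ on all of $\mathcal G$.

Start at $x=0$. If $\norm{\hat g(x)}\le3\eps/4$, stop; then
$\norm{\nabla f(x)}\le\eps$. Otherwise move to
$\Round_\rho\big(x-\frac\eps4\hat g(x)/\norm{\hat g(x)}\big)$. Since
$\ip{\nabla f,\hat g}/\norm{\hat g}\ge\eps/2$, this step decreases $f$ by at least
\[
\frac{\eps^2}8-\rho-\frac12\Big(\frac\eps4+\rho\Big)^2\ge\frac{\eps^2}{16}.
\]
So there are at most $16/\eps^2$ steps. Each has length at most $0.26\,\eps$, and
hence the iterates stay in $\mathcal G$. \hfill$\square$

\end{document}
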